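\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LR}{\Lambda_{\R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title[K\"ahler manifolds with parabolic geometries]{Compact K\"ahler manifolds with holomorphic parabolic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify, up to finite covering, the compact K\"ahler manifolds which carry a holomorphic parabolic geometry, for every model and every Kodaira dimension. We assume neither flatness, regularity, normality nor abundance. After dropping, the universal covering space is a product of Euclidean spaces, bounded symmetric domains, and products of a half plane with a Euclidean space. The last occur only for projective connections.
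\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Every compact Riemann surface carries a projective connection. In higher dimensions, holomorphic parabolic geometries are scarce. Kobayashi and Ochiai found that, among K\"ahler--Einstein manifolds, projective connections and conformal structures occur only on the model and on quotients of tori and of bounded symmetric domains. Jahnke and Radloff then discovered projective connections on certain families of abelian varieties over Shimura curves.

McKay \cite{McKay} recently studied all models at once. He classified the geometries on varieties of general type. He showed that, granting abundance, any other smooth projective variety with a minimal parabolic geometry is finitely covered by an abelian group scheme. He left open which group schemes occur, and whether any occur, apart from tori, for irreducible models which are not cominuscule. We answer these questions, in the K\"ahler category.

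Take an effective irreducible flag variety $(X,G)$, with graded Lie algebra $\g=\g_-\oplus\g_0\oplus\g_+$. A \emph{block} for $(X,G)$ is one of the following complex manifolds $Y$, with a transitive real Lie group $L$ of biholomorphisms.
\begin{itemize}
\item \emph{Euclidean}, for any $(X,G)$: $Y$ is the vector space $\g_-$, and $L$ is generated by the translations and a maximal compact subgroup of $G_0$.
\item \emph{Hermitian}, for $(X,G)$ cominuscule: $Y\subset X$ is the dual bounded symmetric domain, and $L$ is the identity component of its automorphism group.
\item \emph{Jacobi}, for $(X,G)=(\mathbb{P}^{m+1},\mathrm{PGL}_{m+2})$ with $m\ge1$: $Y=\mathbb{H}\times\C^m$, where $\mathbb H$ is the upper half plane, and $L$ consists of the maps
\[
(z,w)\mapsto\left(\frac{az+b}{cz+d},\frac{Aw+uz+v}{cz+d}\right),\quad
\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\mathrm{SL}_2(\R),\ A\in\mathrm{O}(m),\ u,v\in\R^m .
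\]
\end{itemize}

\begin{theorem}\label{thm:main}
Take an effective flag variety $(X,G)$, with irreducible factors $(X_i,G_i)$, and a compact K\"ahler manifold $M$. The following are equivalent.
\begin{enumerate}
\item Some finite \'etale covering of $M$ carries a minimal holomorphic $(X,G)$-geometry.
\item Some finite \'etale covering of $M$ is $\Gamma\backslash\prod_iY_i$, where each $(Y_i,L_i)$ is a block for $(X_i,G_i)$ and $\Gamma\subset\prod_iL_i$ is a torsion free cocompact lattice.
\end{enumerate}
The Kodaira dimension of $M$ is then the sum of $\dim X_i$ for each Hermitian block and $1$ for each Jacobi block.
\end{theorem}

Every parabolic geometry on a compact K\"ahler manifold is lifted from a minimal one along a bundle of flag varieties, so the theorem accounts for all of them. For irreducible models it says the following.

\begin{corollary}\label{cor:simple}
Suppose that a compact K\"ahler manifold $M$ carries a minimal holomorphic parabolic geometry with effective irreducible model $(X,G)$, and is not finitely covered by a torus. Then $(X,G)$ is cominuscule. Either the universal covering space of $M$ is the domain dual to $X$, or $(X,G)=(\mathbb{P}^{m+1},\mathrm{PGL}_{m+2})$ and $M$ is finitely covered by a quotient of the Jacobi block.
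\end{corollary}

\subsection{Background}
We use \cite{CS} for parabolic geometries and \cite{Kobayashi} for stability and the Bochner technique. Manifolds are connected. Chern classes have real coefficients.

\section{The structure of this paper}
Section~\ref{sec:cartan} fixes terminology. Section~\ref{sec:art} reviews earlier work, states a structure theorem for arbitrary Cartan geometries, and lists the theorems we quote. Sections~\ref{sec:flag} and~\ref{sec:psef} contain lemmas on flag varieties and on line bundles. In section~\ref{sec:weyl} we show that factors which are not cominuscule have vanishing first Chern class.

In section~\ref{sec:sym} we use local symmetries to find tori in $M$. In section~\ref{sec:tori} we show that these tori form a smooth family. In section~\ref{sec:KS} we see that a parabolic geometry almost forbids the tori to vary. We prove theorem~\ref{thm:main} in section~\ref{sec:proof} and apply it in section~\ref{sec:examples}.

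\section{Cartan geometries}\label{sec:cartan}
Take a complex homogeneous space $X=G/P$. A holomorphic \emph{$(X,G)$-geometry}, or \emph{Cartan geometry}, on $M$ is a holomorphic principal $P$-bundle $\G\to M$ with an equivariant holomorphic parallelism $\omega\colon T\G\to\g$ which is the Maurer--Cartan form on the fibers. The vector bundle $\G\times^P\g$ has a holomorphic connection, and $TM=\G\times^P(\g/\mathfrak p)$ is a quotient of it.

If $P\subset P'$, a $(G/P',G)$-geometry $\G\to M'$ \emph{lifts} to a $(G/P,G)$-geometry on $\G/P$, which is said to \emph{drop} to $M'$. A geometry is \emph{parabolic} if $G$ is connected semisimple and $P$ is parabolic. A parabolic geometry is \emph{minimal} if it does not drop to a lower dimension. Dividing by the kernel of the action of $G$ on $X$, we can always make the model effective.

\section{The state of the art}\label{sec:art}
\subsection{Rational curves}
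Biswas and McKay \cite[theorem 2]{BM} proved that every holomorphic Cartan geometry on a compact K\"ahler manifold drops, along a bundle of flag varieties, to a compact K\"ahler manifold with no rational curves. So a parabolic geometry is minimal just when $M$ contains no rational curve.

Their theorem also holds in Fujiki's class. Manifolds in that class without rational curves are K\"ahler, by Hacon, Li and Xie \cite[corollary 1.4]{HLX}. So our results extend to Fujiki's class.

\subsection{Earlier classifications}
For K\"ahler--Einstein manifolds, see \cite{KO1,KO2,McKayKE}. Jahnke and Radloff classified the smooth projective varieties with \emph{flat} projective connections \cite{JR1} or \emph{flat} conformal structures \cite{JR2}. Their use of the Shafarevich map and of the Arakelov inequality is a model for ours. Curved structures of these two types were known on projective threefolds \cite{BD,JR3}. For flat geometries with other models, see \cite{BM2}.

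The closest work is \cite{McKay}, which bounds the Kodaira dimension by invariants of the model, and obtains a torus fibration under the assumption of abundance. Proofs of abundance have since been announced \cite{OpenAI}. They would remove that assumption, but would not say which fibrations occur. We do not use them, since our varieties allow a direct argument.

\begin{theorem}\label{thm:fibration}
Take a compact K\"ahler manifold $M$ with no rational curves. Suppose that $TM$ is a quotient of a vector bundle with a holomorphic connection, as it is if $M$ carries any holomorphic Cartan geometry. After replacing $M$ by a finite \'etale covering:
\begin{enumerate}
\item There is a holomorphic submersion $f\colon M\to S$ whose fibers are complex tori, where $S$ is a point or has ample canonical bundle.
\item Let $\Lambda$ be the local system of lattices of these tori, and $V\to S$ the holomorphic bundle of their Lie algebras, so that $V=\LR$ as real vector bundles. The universal covering space $\tilde M$ is biholomorphic to the total space $\tilde S\times\LR$ of the pullback of $V$ to $\tilde S$. The group $\pi_1(M)$ acts by $g(z,v)=(gz,gv+c(g))$ for a cocycle $c\colon\pi_1(M)\to\LR$.
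\end{enumerate}
Moreover $K_M$ is semiample and $M$ has Kodaira dimension $\dim S$.
\end{theorem}

\subsection{Theorems we quote}
Take a compact K\"ahler manifold $N$.
\begin{enumerate}
\item[(A)] If $N$ is not uniruled, then $K_N$ is pseudoeffective \cite[theorem 1.1]{Ou}, as is the determinant of every torsion free quotient of $(\Omega^1_N)^{\otimes j}$ \cite[theorem 1.4]{CaoPaun}. These two sources are preprints. For projective $M$ we need only the published projective case \cite{BDPP,CP}.
\item[(B)] If $I\subset\Omega^1_N$ is a subbundle with $\det I$ pseudoeffective, then $I^\perp$ is integrable \cite{Demailly}.
\item[(C)] If $I\subset \Omega^1_N$ is a direct summand, then $c_1(I)$ lies in the summand $H^1(N,I)$ of $H^1(N,\Omega^1_N)$ \cite[lemma 3.1]{Beauville}.
\item[(D)] If $K_N$ is pseudoeffective, every saturated subsheaf of $TN$ with $c_1=0$ is a subbundle \cite[theorem 5.2]{LPT}.
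\item[(E)] Suppose that a representation of $\pi_1(N)$ has torsion free, Zariski dense image in a semisimple group. Then there is a holomorphic surjection with connected fibers from $N$ to a normal projective variety of general type (possibly a point), such that the representation is trivial on each fiber \cite[th\'eor\`eme 1]{CCE}.
\item[(F)] If $N$ is not uniruled, the identity component of its automorphism group is a compact torus \cite{Fujiki}.
\item[(G)] The cohomology of a polarized real variation of Hodge structure on $N$ carries a real Hodge structure, whose Hodge filtration comes from that of the holomorphic de Rham complex, and the associated spectral sequence degenerates at $E_1$ (Deligne; see \cite[\S2]{Zucker}).
\end{enumerate}

\section{Flag varieties}\label{sec:flag}
In this section $(X,G)$ is effective and irreducible, so $G$ is simple and adjoint. Its Lie algebra is graded as $\g_{-k}\oplus\dots\oplus\g_k$, with $\mathfrak p=\g_{\ge0}$ and $P=G_0\ltimes\exp\g_+$. The Killing form identifies $\g_+$ with $(\g/\mathfrak p)^*$. The space $\g_1$ generates $\g_+$, and its centralizer is $\g_k$. We write $e_\beta$ and $h_\beta$ for root vectors and coroots.

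\begin{lemma}[cf.~\cite{McKay}]\label{lem:pairing}
For $1\le j<k$, let $\chi_j$ be the trace of the action of $\g_0$ on $\g_{>j}$. The pairing $\chi_j([\Upsilon,\xi])$ of $\Upsilon\in\g_j$ with $\xi\in\g_{-j}$ is nondegenerate.
\end{lemma}
\begin{proof}
The pairing is diagonal in root vectors, with entries $\chi_j(h_\beta)$. The space $\g_{>j}$ is invariant under $h_\beta$ and $e_\beta$. By the representation theory of $\mathfrak{sl}_2$, we have $\chi_j(h_\beta)>0$ unless it is also invariant under $e_{-\beta}$. Since $j<k$, some root $\gamma$ of degree $1$ has $\beta+\gamma$ a root. Then $e_{-\beta}$ takes $e_{\beta+\gamma}$ out of $\g_{>j}$.
\end{proof}

The model is \emph{cominuscule} if $k=1$; suppose so for the rest of this section. Then $T:=\g_{-1}$ is an irreducible $\g_0$-module, and $\g_0\subseteq\End T$ contains the scalars. Let $\varpi\colon\End T\to\g_0$ be the orthogonal projection for the trace form. For $\xi\in T$ and $\Upsilon\in\g_1$, write $\{\xi,\Upsilon\}\in\End T$ for the action of $[\xi,\Upsilon]$. Scale the identification $\g_1=T^*$ so that
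\[
\tr\{\xi,\Upsilon\}=\Upsilon(\xi).
\]
Call the model \emph{projective} if it is $(\mathbb P^n,\mathrm{PGL}_{n+1})$. In that case $\g_0=\End T$ and
\begin{equation}\label{eq:proj}
(n+1)\{\xi,\Upsilon\}\eta=\Upsilon(\xi)\eta+\Upsilon(\eta)\xi .
\end{equation}

\begin{lemma}\label{lem:prolong}
Suppose that the model is not projective. Take $\rho\in T^*\otimes S^2T$. If the contraction of $\rho$ with every $\Upsilon\in T^*$ is a trace free element of $\g_0$, then $\rho=0$.
\end{lemma}
\begin{proof}
As a symmetric map $T^*\times T^*\to T^*$, $\rho$ lies in the first prolongation of $\g_0\subset\End\g_1$. Outside the projective case this prolongation is $\g_{-1}$, by \cite[theorem 5.3]{Yamaguchi} applied to the opposite grading. So the contraction with $\Upsilon$ is $\{\xi,\Upsilon\}$ for a fixed $\xi\in T$. Taking traces gives $\xi=0$.
\end{proof}

\begin{lemma}\label{lem:trace}
Take a subspace $0\ne V\subsetneq T$, and suppose that $\varpi$ preserves $\mathfrak n:=\Hom(T/V,V)\subset\End T$. There is a number $a>0$, in a finite set depending only on the model, such that for all $\xi\in T$ and $\Upsilon\in V^\perp$, the map $\{\xi,\Upsilon\}$ preserves $V$ and has trace $a\Upsilon(\xi)$ on $V$. For the projective model, $a=\dim V/(n+1)$.
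\end{lemma}
\begin{proof}
The stabilizer of $V$ in $\End T$ is $\mathfrak n^\perp$. So its stabilizer $\mathfrak q\subset\g_0$ is the orthogonal complement in $\g_0$ of $\mathfrak u:=\varpi(\mathfrak n)=\g_0\cap\mathfrak n$. The subalgebra $\mathfrak u$ consists of nilpotents, so it lies in the nilradical of a Borel subalgebra. That Borel subalgebra lies in $\mathfrak q$. Hence $\mathfrak q$ is parabolic, with nilradical $\mathfrak u$. (This is an argument of Atiyah and Bott \cite{AB}.)

The $\mathfrak u$-invariants in the irreducible module $\g_1$ form an irreducible $\mathfrak q$-module, the top eigenspace of a grading element of $\mathfrak q$. They contain the nonzero $\mathfrak q$-module $V^\perp$, so they equal it. Comparing eigenvalues, $[T,V^\perp]\subseteq\mathfrak q$ and $[V,V^\perp]\subseteq\mathfrak u$. The trace on $V$ is therefore a $\mathfrak q$-invariant pairing of $T/V$ with $V^\perp$. By Schur's lemma it is $a\Upsilon(\xi)$ for some $a$.

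Pick a Cartan subalgebra inside $\mathfrak q$. Since $\g_1$ is irreducible, it has a root $\beta$ in $V^\perp$ and a root $\gamma_0$ outside $V^\perp$ with $\gamma_0-\beta$ a root. For every root $\gamma$ of $\g_1$, the sum $\gamma+\beta$ is not a root. So $\gamma(h_\beta)\ge0$, and $\gamma_0(h_\beta)>0$. Taking $\xi=e_{-\beta}$ and $\Upsilon=e_\beta$,
\[
a=\sum_{e_\gamma\in\g_1\setminus V^\perp}\gamma(h_\beta)\Big/\sum_{e_\gamma\in\g_1}\gamma(h_\beta)>0 .
\]
The last assertion follows from \eqref{eq:proj}.
\end{proof}

\section{Pseudoeffective line bundles}\label{sec:psef}
Take a compact K\"ahler manifold $M$ which is not uniruled. A line bundle $\mathcal L$ is \emph{dominated} if $tK_M-\mathcal L$ is pseudoeffective for some $t>0$. A meromorphic function is \emph{dominated} if its polar divisor is.

\begin{lemma}\label{lem:dom}
A line bundle is dominated if it has a nonzero map to some $(\Omega^1_M)^{\otimes j}$, or to a vector bundle with a holomorphic connection.
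\end{lemma}
\begin{proof}
The determinant of any subsheaf of $(\Omega^1_M)^{\otimes j}$ is dominated: saturate it and apply (A) to the quotient.

Now take a nonzero map $\mathcal L\to W$, where $W$ has a holomorphic connection $\nabla$. Let $W_{-1}=0$, let $W_0$ be the saturation of the image, and let $W_{j+1}$ be the saturation of $W_j+\nabla_{TM}W_j$. The sequence stabilizes at a $\nabla$-invariant subsheaf $W_l$. Its determinant has a holomorphic connection, so $c_1(W_l)=0$. Differentiating $j$ times gives a generically surjective $\mathcal O$-linear map $\mathcal L\otimes TM^{\otimes j}\to W_j/W_{j-1}$. So $\mathcal L\otimes(W_j/W_{j-1})^*$ is a subsheaf of $(\Omega^1_M)^{\otimes j}$, and its determinant is dominated. The first Chern classes of these subsheaves sum to $(\operatorname{rank}W_l)\,c_1(\mathcal L)$.
\end{proof}

\section{Weyl structures}\label{sec:weyl}
Take a minimal parabolic geometry $\G\to M$ on a compact K\"ahler manifold, with effective model. The factors of the model split the tangent bundle as $TM=\bigoplus T_i$. Fix a factor $i$. In this section $\g_j$ and $G_0$ refer to that factor, and $\xi_i$ is the component in $T_i$ of a tangent vector $\xi$.

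A \emph{local Weyl structure} is a holomorphic reduction of $\G$ to the Levi factor of $P$ over an open set. On it, $\omega_-$ identifies $T_i$ with the bundle associated to $\g_-$, and $\omega_0$ is a holomorphic connection. In the $i$th factor, any two differ by $\exp\Upsilon$ with $\Upsilon$ valued in $\g_+$, and modulo $\g_+$ the form $\omega$ changes to $\Ad(\exp\Upsilon)^{-1}\omega$. Changes in other factors do not affect the $i$th component of $\omega$.

The first half of the next proposition is due to McKay \cite{McKay} for projective $M$; the reduction is the one he calls the boosh. We give a short version of his argument.

\begin{proposition}\label{prop:noncomin}
If the $i$th factor is not cominuscule, then $T_i$ has a holomorphic reduction of structure group to $G_0\subset\mathrm{GL}(\g_-)$, and $c_1(T_i)=0$.
\end{proposition}
\begin{proof}
Split $\g_+$ into weight spaces $\g^\lambda$ for the center of $\g_0$. Each gives a vector bundle $E^\lambda$ on $M$, with $\exp\g_+$ acting trivially. A character of $G_0$ is determined by its restriction to the center. So $c_1(E^\lambda)=\dim\g^\lambda\cdot\epsilon(\lambda)$, with $\epsilon$ additive in $\lambda$. If $\lambda$ has degree $1$, then $E^\lambda$ is a quotient of $\Omega^1_M$, so $\epsilon(\lambda)$ is pseudoeffective by (A). Every weight is a sum of weights of degree $1$, so every $\epsilon(\lambda)$ is pseudoeffective.

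For $1\le j<k$, let $I_j\subset\Omega^1_M$ be the subbundle associated to $\g_{>j}$. Its determinant is pseudoeffective, so $I_j^\perp$ is integrable by (B). Lie differentiation gives a partial connection on $\det I_j$ along $I_j^\perp$. Say that a local Weyl structure satisfies \emph{condition $j$} if its connection on $\det I_j$ agrees with this one along $\omega_-^{-1}(\g_{-j})\subset T_i$.

Change the Weyl structure by $\exp\Upsilon$ with $\Upsilon\in\g_{\ge j}$. For $\xi\in I_j^\perp$, this leaves $\omega_-(\xi)$ unchanged and changes $\omega_0(\xi)$ by $-[\Upsilon_j,\omega_{-j}(\xi)]$. So conditions $1,\dots,j-1$ are unaffected, and by lemma~\ref{lem:pairing} exactly one $\Upsilon_j$ achieves condition $j$. Hence local Weyl structures satisfying all of the conditions exist, and are unique in the $i$th factor up to $\exp\g_k$. That group acts trivially on $\g/\mathfrak p$. We obtain the reduction of $T_i$, and a global splitting $T_i^*=\bigoplus_\lambda E^\lambda$.

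By (C), $\epsilon(\lambda)\in H^1(M,E^\lambda)$, and these subspaces of $H^1(M,\Omega^1_M)$ are independent. Take $\lambda$ of degree $1$. Since $k\ge2$, there is a weight $\mu$ of degree $1$ such that $\lambda+\mu$ is a weight. The component of $\epsilon(\lambda+\mu)=\epsilon(\lambda)+\epsilon(\mu)$ in $H^1(M,E^\lambda)$ reads $0=\epsilon(\lambda)$, or $0=2\epsilon(\lambda)$ if $\mu=\lambda$. So $\epsilon=0$.
\end{proof}

\begin{lemma}\label{lem:atiyah}
Suppose that the $i$th factor is cominuscule. Take a Hermitian metric on $\det T_i$ with curvature $\Theta$, and let $\theta(\bar\zeta):=\Theta(\cdot,\bar\zeta)|_{T_i}\in T_i^*$. Then $T_i$ has a smooth $(1,0)$-connection whose curvature has $(1,1)$-part
\[
R(\xi,\bar\zeta)=\{\xi_i,\theta(\bar\zeta)\}.
\]
\end{lemma}
\begin{proof}
The connections on $T_i$ of two local Weyl structures differ by $\xi\mapsto\{\xi_i,\Upsilon\}$ for a section $\Upsilon$ of $T_i^*$. Given one of them, $\nabla$, there is a unique smooth $\Upsilon$ such that $\nabla_\xi+\{\xi_i,\Upsilon\}$ induces the Chern connection of $\det T_i$ in the directions of $T_i$. By uniqueness these connections glue. Since $\nabla$ is holomorphic, applying $\bar\partial$ gives the formula.
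\end{proof}

\section{Local symmetries}\label{sec:sym}
In this section and the next, $M$ is as in theorem~\ref{thm:fibration}. Let $\Pi\colon\mathcal A\to TM$ be the given surjection from a bundle with holomorphic connection.

The local system in the next lemma is Gromov's \cite{Gromov}; see \cite{Dumitrescu} for holomorphic Cartan geometries. What we add is that the differential invariants are dominated.

\begin{lemma}\label{lem:killing}
There are a flat vector bundle $\K$, a holomorphic bundle map $\K\to TM$, and dominated meromorphic functions $h_1,\dots,h_l$, such that at the generic point the image of $\K$ is $\bigcap_j\ker dh_j$.
\end{lemma}
\begin{proof}
Let $\mathcal B\to M$ be the frame bundle of $\mathcal A$, with structure group $\mathrm{GL}_e$. Each $u\in\C^e$ gives a vector field on $\mathcal B$, whose value at a frame $b$ is the horizontal lift of $\Pi(bu)$. These fields and the generators of the structure group span a finite dimensional $\mathrm{GL}_e$-module $U_1$, which spans every tangent space. Let $U_{j+1}:=U_j+[U_1,U_j]$. A \emph{symmetry} is a local holomorphic vector field commuting with $U_1$.

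Near any point of $\mathcal B$, pick a frame $\xi_a$ from $U_1$, and define a holomorphic connection on $T\mathcal B$ by $\nabla_{\xi_a}s:=[\xi_a,s]$. Symmetries are parallel. So they are determined by their value at a point, and continue analytically along every path. They are $\mathrm{GL}_e$-invariant, so they form a local system $\K$ on $M$, with a map $\K\to TM$.

The kernel of the evaluation $U_j\to T_b\mathcal B$ defines an equivariant holomorphic map $\Phi_j$ from $\mathcal B$ to a Grassmannian. Where the $\xi_a$ form a frame, the coordinates of $\Phi_j$ are the coefficients in that frame of the elements of $U_j$. Their derivatives along the $\xi_a$ are polynomials in the coordinates of $\Phi_{j+1}$. Pick $j\ge2$ for which $\Phi:=\Phi_j$ has maximal generic rank. Generically, $\mathcal D:=\ker d\Phi$ equals $\ker d\Phi_{j+1}$, so $\nabla$ preserves $\mathcal D$. If $[\xi_a,\xi_b]=\sum c_{ab}^t\xi_t$, the curvature of $\nabla$ takes $s$ to $-\sum s(c^t_{ab})\xi_t$, which vanishes for $s\in\mathcal D$. The parallel sections of $\mathcal D$ commute with the $\xi_a$ and kill all coefficients, so they are symmetries. Conversely, symmetries preserve $\Phi$. So generically the symmetries span $\mathcal D$.

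Let $Z$ be the Zariski closure of the image of $\Phi$ in the Pl\"ucker embedding. By Rosenlicht's theorem, finitely many invariant rational functions $h_j$ cut out the generic $\mathrm{GL}_e$-orbits in $Z$. Composed with $\Phi$, they descend to meromorphic functions on $M$. Generically, the common kernel of their differentials is the projection of $\mathcal D$, which is the image of $\K$.

Take one of these functions, $h$. In the homogeneous coordinate ring of $Z$, consider the forms $q$ of degree $m$ for which $hq$ is again a form. For some $m>0$ they make up a nonzero $\mathrm{GL}_e$-module. Let $W\to M$ be the bundle associated to the dual module; it has a holomorphic connection. The bundle $\Phi^*\mathcal O(1)=\det T\mathcal B$ is equivariantly the pullback of $K_M^{-1}$. So $q\mapsto q\circ\Phi$ is a nonzero holomorphic section $\sigma$ of $W\otimes K_M^{-m}$, and $h\sigma$ is also holomorphic. If $D$ is the polar divisor of $h$, we get a nonzero map $\mathcal O(D)\otimes K_M^m\to W$. By lemma~\ref{lem:dom}, $h$ is dominated.
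\end{proof}

\begin{proposition}\label{prop:almost}
After replacing $M$ by a finite \'etale covering, there is a meromorphic map $\psi\colon M\dashrightarrow Z$ to a compact complex space which restricts to a proper submersion $M^\circ\to Z^\circ$ of dense Zariski open sets, such that:
\begin{enumerate}
\item the fibers of $M^\circ\to Z^\circ$ are finite \'etale quotients of tori;
\item there are $\dim Z$ independent dominated functions on $M$ which are constant on those fibers.
\end{enumerate}
\end{proposition}
\begin{proof}
Pass to a finite covering on which the monodromy of $\K$ has connected Zariski closure, and has torsion free image modulo the radical of that closure. Apply (E) to the semisimple quotient, to get $\varphi\colon M\to B$. Pluricanonical forms on a resolution of $B$ pull back to sections of tensor powers of $\Omega^1_M$. By lemma~\ref{lem:dom} their ratios are dominated, and they generate the function field of $B$.

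Take a fiber $N$ of $\varphi$ over a smooth point of $B$ which is a regular value. The monodromy of $\K|_N$ lies in a connected solvable group. So $\K|_N$ is an iterated extension of line bundles with $c_1=0$. Call such bundles \emph{triangular}. A nonzero map between line bundles with $c_1=0$ is an isomorphism. It follows by induction that maps between triangular bundles have constant rank and triangular kernel. The normal bundle of $N$ is trivial, so the kernel $\K'$ of $\K|_N\to TM|_N/TN$ is triangular.

Let $\F_N\subseteq TN$ be the saturation of the image of $\K'$, of rank $r$. The map $\bigwedge^r\K'\to\det\F_N$ is nonzero, so it induces a nonzero map to $\det\F_N$ from a line bundle with $c_1=0$. By (A), $-\det\F_N$ is pseudoeffective. So that map has no zeroes, and $c_1(\F_N)=0$. By (D), $\F_N$ is a subbundle. Since $\bigwedge^r\K'\to\det\F_N$ is onto, so is $\K'\to\F_N$. Thus $\F_N$ is nef with $c_1=0$, and all of its Chern classes vanish \cite[corollary 1.19]{DPS}.

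The ranks of $\K\to\varphi^*TB$ and $\K\to TM$ are therefore constant along each such fiber. So over a dense Zariski open subset of $B$, the $\F_N$ form a subbundle $\F\subseteq TM$. Generically $\F$ is tangent to the fibers of $(h_1,\dots,h_l,\varphi)$. The closure of a component of a generic fiber is an irreducible $r$-dimensional analytic set tangent to the regular foliation $\F$, so it is a compact leaf. This leaf has vanishing Chern classes, so it is a finite \'etale quotient of a torus by Yau's theorem.

Let $Z$ be the closure of the family of generic leaves in the cycle space of $M$. It is compact, and the universal cycle is bimeromorphic to $M$; this defines $\psi$. Any cycle of the family which meets a generic leaf is a limit of leaves, so contains that leaf, and so equals it by comparison of volumes. By Zariski's main theorem, $\psi$ is holomorphic near the generic leaf.
\end{proof}

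\section{Families of tori}\label{sec:tori}
We now show that these tori do not degenerate. For smooth models of torus fibrations under hypotheses on the fundamental group, see \cite[theorem 6.3]{Kollar} and \cite{CCE}. We use only the absence of rational curves.

\begin{lemma}\label{lem:nozero}
Take a reduced irreducible compact complex space $D$ with a finite map to $M$. The flow of a nonzero holomorphic vector field on $D$ has no fixed point.
\end{lemma}
\begin{proof}
The complex flow lifts to an equivariant K\"ahler resolution $D'$, which is not uniruled. By (F) it preserves a metric on $D'$. Suppose that $y_0\in D'$ lies over a fixed point. For $y$ near $y_0$, the orbit of $y$ stays near that of $y_0$, so maps into a coordinate ball of $M$. By Liouville's theorem it maps to a point. As $D'\to M$ is generically finite, the flow is trivial.
\end{proof}

Take $\psi$ as in proposition~\ref{prop:almost}, with fibers of dimension $r$, and a K\"ahler form $\alpha$ on $M$. For $x\in M^\circ$, the fundamental group of the fiber through $x$ is crystallographic. Its subgroup of translations $\Lambda_x$ is characteristic, and the associated covering of the fiber is a torus $A_x$ with origin over $x$. The $\Lambda_x$ form a local system $\Lambda$ of rank $2r$ on $M^\circ$. Each $\Lambda_x$ is a lattice in the tangent space of the fiber, so the local sections of $\Lambda$ are commuting holomorphic vector fields.

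\begin{lemma}\label{lem:extend}
The local system $\Lambda$ extends to $M$, and its local sections extend to holomorphic vector fields.
\end{lemma}
\begin{proof}
Analytic sets of codimension two affect neither local systems nor holomorphic vector fields. So work near a point where $M\setminus M^\circ$ is a smooth hypersurface and the foliation by fibers of $\psi$ is regular. The hypersurface is tangent to the foliation, because $M^\circ$ is a union of compact leaves. Take a transverse disk $\sigma\colon\Delta\to M$ meeting the hypersurface at $t=0$.

The fibers through the points $\sigma(t)$, $t\neq0$, form a family with analytic closure in $\Delta\times M$, because $\psi\circ\sigma$ extends holomorphically to $0$. The tori $A_{\sigma(t)}$ form a finite \'etale covering of this family. By the Grauert--Remmert theorem it extends to a normal space, finite over $\Delta\times M$. After a base change $t=s^m$ and normalization, we get a proper family $\mathcal X\to\Delta$ whose central fiber $X_0$ is reduced, connected and finite over $M$.

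The direct image of the sheaf of vertical vector fields on $\mathcal X$ is torsion free of rank $r$, so free. Take a basis $v_1,\dots,v_r$; these fields commute. A nontrivial constant linear combination $v$ of them is not divisible by $s$, so is nonzero on some component of $X_0$. By lemma~\ref{lem:nozero} it has no fixed point on that component. It is then nonzero on each adjacent component, and so by connectedness it has no fixed point on $X_0$. Hence $\C^r$ acts on $X_0$ with all orbits of dimension $r$. So $X_0$ is smooth and homogeneous, hence a torus, and $\mathcal X\to\Delta$ is a smooth family of tori.

The $m$th roots of unity act on $\mathcal X$. The plaques of the foliation through the points $\sigma(s^m)$ give an injective map $\Delta\times\mathbb B^r\to\Delta\times M$, with $\mathbb B^r$ a ball. It lifts to $\mathcal X$ over $s\ne0$, taking the centers of the balls to the origins of the tori. The lift extends over $s=0$ by finiteness, and is equivariant for the roots of unity acting on $\Delta$ alone. So the roots of unity fix an open subset of $X_0$, and therefore all of $X_0$. Hence $\Lambda$ has trivial monodromy around $t=0$.

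The lattice vectors of the smooth family $\mathcal X$ are holomorphic vector fields on $\mathcal X$. So the sections of $\Lambda$ are bounded along $\sigma$. This holds for every transverse disk, so their Laurent series have no polar part.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:fibration}]
\emph{A torus action.} The class of $\alpha$ gives a flat symplectic form $Q$ on $\LR$, which polarizes the complex structures $J_x$ of the tori $A_x$. Locally, $x\mapsto J_x$ is a holomorphic map from $M^\circ$ to the Siegel space, a bounded convex domain. By Riemann extension and the maximum principle, it extends to $M$ with values in that domain.

On $\tilde M$ the local system is constant, so each $v\in\LR$ is a real holomorphic vector field. By compactness of $M$, its squared length at $x$ is at most a fixed multiple of $Q(v,J_xv)$. By continuity from $M^\circ$, $J_x$ is constant along trajectories. So these vector fields are complete, and $\LR$ acts on $\tilde M$ by biholomorphisms. Again by continuity, $\Lambda$ acts by deck transformations. The deck group $\Gamma$ normalizes this action.

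The orbit maps $u_x\colon\LR/\Lambda\to M$ are all homotopic, so $\int u_x^*\alpha^r\neq0$. Each has constant rank, so each is an immersion. Their images are the leaves of a regular holomorphic foliation.

\emph{Making the action free.} Pass to a finite covering so that $\Gamma$ acts trivially on $\Lambda/3\Lambda$. Its image in $\mathrm{GL}(\Lambda)$ is then torsion free. Average $\alpha$ on $\tilde M$ over $\LR/\Lambda$. The result is a $\Gamma$-invariant K\"ahler form $\bar\alpha$, with $\bar\alpha(v,w)=Q(v,w)$ for $v,w\in\LR$. The $1$-forms $\bar\alpha(\cdot,w)$ are closed, so there is a map $p\colon\tilde M\to\LR$ with $Q(dp,w)=\bar\alpha(\cdot,w)$ for all $w$. It satisfies
\begin{equation}\label{eq:p}
p(v\cdot x)=p(x)+v,\qquad p(gx)=g\,p(x)+c(g)\qquad(v\in\LR,\ g\in\Gamma),
\end{equation}
for a cocycle $c$ which restricts to the identity on $\Lambda$. The conditions defining such cocycles are linear equations with rational coefficients, so there is one, $c'$, with values in $\Lambda_{\mathbb Q}$. Its denominators are bounded, as $\Gamma$ is finitely generated. Replace $\Gamma$ by the finite index subgroup $\{g: c'(g)\in\Lambda\}$, which contains $\Lambda$.

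Suppose that $v\cdot x=gx$. Then $g$ preserves $\Lambda$, $Q$ and $J_x$, so it acts on $\Lambda$ with finite order, and hence trivially. So $(jv)\cdot x=g^jx$ for all integers $j$. As $u_x$ has finite fibers, $jv\in\Lambda$ for some $j>0$. Then $g^j=jv$ in $\Gamma$, and applying $c'$ gives $v=c'(g)\in\Lambda$. So every $u_x$ is injective. The leaf space $S$ is therefore a compact complex manifold, and $f\colon M\to S$ is a holomorphic submersion with torus fibers. The fiber integral $f_*\alpha^{r+1}$ is a K\"ahler form on $S$.

\emph{The universal covering space.} By \eqref{eq:p}, $\tilde M/\LR=\tilde S$, and $p$ identifies $\tilde M$ smoothly with $\tilde S\times\LR$, the total space of $V$. This identification is holomorphic just when $p\circ\sigma$ is a holomorphic section of $V$ for every local holomorphic section $\sigma$ of $\tilde M\to\tilde S$. The forms $\bar\partial(p\circ\sigma)$ glue to a $\bar\partial$-closed $V$-valued $(0,1)$-form on $S$.

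By (G), $H^1(S,\LR)$ has a Hodge structure of types $(1,-1)$, $(0,0)$ and $(-1,1)$, whose last piece is $H^1(S,\mathcal O(V))$. The real points surject to that piece. Also, every $\bar\partial$-exact $V$-valued $(0,1)$-form is the $(0,1)$-part of an exact $\LR$-valued form. So our form is the $(0,1)$-part of a closed $\LR$-valued $1$-form on $S$. Subtract a primitive of that $1$-form from $p$. Then \eqref{eq:p} still holds, with a new cocycle, and the identification is holomorphic. This proves (2).

\emph{The base.} A rational curve in $S$ would lift to $\tilde S$, and then along the zero section to $\tilde M$. So $S$ has none. We have $K_M=f^*(K_S+\det V^*)$. The bundle $V^*$ is a subbundle of the flat bundle $\Lambda_\C^*$, so $\det V^*$ is dominated on $S$ by lemma~\ref{lem:dom}.

The functions in proposition~\ref{prop:almost} descend to $\dim S$ independent meromorphic functions on $S$. The sum $D$ of their polar divisors is big. For some $t>0$, the class $f^*(t(K_S+\det V^*)-D)$ is pseudoeffective. Wedging a positive current in this class with $\alpha^r$ and pushing forward, we see that $t(K_S+\det V^*)-D$ is pseudoeffective. So $D$ is dominated, and $K_S$ is big. Thus $S$ is Moishezon and K\"ahler, hence projective. Having general type and no rational curves, it has ample canonical bundle \cite[p.~219]{Debarre}.

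Finally, $\det V^*$ is nef, so $K_M$ is the pullback of an ample line bundle. Semiampleness and Kodaira dimension descend through finite \'etale coverings.
\end{proof}

\section{The Kodaira--Spencer map}\label{sec:KS}
Take a minimal parabolic geometry with effective model on a compact K\"ahler manifold $M$. Pass to a finite covering as in theorem~\ref{thm:fibration}, and suppose that $d:=\dim S>0$. Omitting pullbacks from the notation, we have
\[
0\to V\to TM\to TS\to0 .
\]
Since $f$ has compact connected fibers, holomorphic sections of pulled back bundles descend to $S$.

Give $S$ its K\"ahler--Einstein form $\alpha_S$. Normalize mean curvature so that $TS$ has mean curvature $-1$, and let the degree of a bundle be the average over $S$ of the trace of its mean curvature. We often use Bochner's principle: holomorphic sections are parallel if the mean curvature vanishes, and are zero if it is negative.

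Give $V$ the Hodge metric, with Chern connection $\nabla$, and identify $\bar V=V^*$. The derivative of the period map is a holomorphic tensor
\[
\rho\in H^0(S,\Omega^1_S\otimes S^2V),
\]
which we read as maps $\rho(\xi)\colon V^*\to V$. We recall three standard facts about variations of Hodge structure \cite{Simpson,VZ}.
\begin{itemize}
\item The flat connection of $\LR=V$ is $v\mapsto\nabla v+\rho(\cdot)\bar v$.
\item The mean curvature of $V$ is $-C$, where $C:=\sum_a\rho(e_a)\rho(e_a)^*$ for a unitary frame $e_a$ of $TS$.
\item Every $\rho$-invariant subsheaf of $V^*\oplus V$ has degree at most $0$, where $\rho$ acts by zero on $V$.
\end{itemize}

\begin{lemma}\label{lem:split}
The projections $\pi_i\colon TM\to T_i$ preserve $V$. They induce splittings $V=\bigoplus V_i$ and $TS=\bigoplus H_i$ on $S$, with $T_i/V_i=H_i$. The $H_i$ are parallel and mutually orthogonal.
\end{lemma}
\begin{proof}
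We claim that $\Hom(V,TS)=0$. If not, since $\Omega^1_S$ is semistable of slope $1$, the bundle $V^*$ has a semistable subsheaf $A$ of slope at least $1$. The image $A'\subseteq V$ of $A\otimes TS$ under $\rho$ is a quotient of a semistable sheaf of nonnegative slope, so $\deg A'\ge0$. Then $A\oplus A'$ is $\rho$-invariant of positive degree, a contradiction.

So each $\pi_i$ preserves $V$. The induced endomorphisms of $TS$ are parallel by Bochner's principle. As $S$ has no flat de Rham factor, each $H_i$ is a sum of de Rham factors.
\end{proof}

Let $m_i$ and $d_i$ be the ranks of $V_i$ and $H_i$.

\begin{lemma}\label{lem:rho}
We have $\rho=\sum\rho_i$ with $\rho_i\in H^0(S,H_i^*\otimes S^2V_i)$. If the $i$th factor is not projective, then $\rho_i=0$.
\end{lemma}
\begin{proof}
The torus $\LR/\Lambda$ acts holomorphically near each fiber $A$ of $f$. Use the action to trivialize $TM|_A$ smoothly. The $\bar\partial$-operator of $TM|_A$ becomes $\bar\partial+\nu$, where $\nu$ is a constant $(0,1)$-form representing the Kodaira--Spencer class. Up to a constant factor, $\nu(\bar v)$ is the nilpotent endomorphism
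\[
TM\to TS\xrightarrow{\ \rho(\cdot)\bar v\ }V\to TM .
\]
Take a holomorphic tensor field of $M$, and expand its restriction to $A$ in a Fourier series. The coefficient $s_\chi$ of a character $\chi$ satisfies $(\ell_\chi(\bar v)+\nu(\bar v))s_\chi=0$ for all $v$, where $\ell_\chi=\bar\partial\log\chi$. If $\chi\neq1$ then $\ell_\chi\neq0$, so $s_\chi=0$ by nilpotence. Therefore
\begin{equation}\label{eq:kills}
\text{every $\nu(\bar v)$ annihilates every holomorphic tensor field of $M$.}
\end{equation}

View $\rho$ as a section of $T^*M\otimes S^2TM$. Its contractions with covectors are the maps $\nu(\bar v)$. By \eqref{eq:kills} they commute with each $\pi_i$. Together with the symmetry of $\rho$, this puts $\rho$ in $\bigoplus_iT_i^*\otimes S^2T_i$, which is the first claim.

Suppose that the $i$th factor is cominuscule but not projective. The projection $\varpi$ of section~\ref{sec:flag} defines a holomorphic tensor field. By \eqref{eq:kills}, $\nu(\bar v)|_{T_i}$ normalizes $\g_0\subset\End T_i$. Since $\g_0$ is reductive, irreducible and contains the scalars, it is its own normalizer. So $\nu(\bar v)|_{T_i}$ is a trace free element of $\g_0$, and lemma~\ref{lem:prolong} gives $\rho_i=0$.

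If the factor is not cominuscule, proposition~\ref{prop:noncomin} gives $0=\deg V_i+\deg H_i\le-d_i$. So $H_i=0$ and $\rho_i=0$.
\end{proof}

As the $H_i$ are orthogonal, $C=\sum C_i$, where $C_i:=\sum_a\rho_i(e_a)\rho_i(e_a)^*$ is semipositive with image in $V_i$. Write $\int$ for the average over $S$. Then
\[
\delta_i:=-\deg V_i=\int\tr(\pi_iC)=\int\tr C_i .
\]
The next lemma is a form of the Arakelov inequality of Viehweg and Zuo \cite{VZ}.

\begin{lemma}\label{lem:arakelov}
We have $\delta_i\le m_i/2$. If equality holds, then $\rho_i$ is parallel, $2C_i$ is the orthogonal projection to $V_i$, and $C_iC_j=0$ for $j\ne i$.
\end{lemma}
\begin{proof}
We can assume $m_i>0$. The bundle $\Omega^1_S\otimes V\otimes V$ has mean curvature $1-C\otimes1-1\otimes C$, and $|\rho_i|^2=\tr C_i$. The Bochner formula for the symmetric tensor $\rho_i$, followed by the Cauchy--Schwarz inequality, gives
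\[
\delta_i=\int|\nabla\rho_i|^2+2\int\tr(CC_i)\ \ge\ 2\int\tr(C_i^2)\ \ge\ \frac2{m_i}\int(\tr C_i)^2\ \ge\ \frac{2\delta_i^2}{m_i}.
\]
If $\delta_i=m_i/2$, each inequality is an equality, and the conclusions follow.
\end{proof}

\begin{proposition}\label{prop:mixed}
If $m_i>0$ and $d_i>0$, then the $i$th factor is projective, $d_i=1$ and $\delta_i=m_i/2$.
\end{proposition}
\begin{proof}
The factor is cominuscule, by the end of the proof of lemma~\ref{lem:rho}. The submanifolds $\tilde S\times\{v\}$ of $\tilde M=\tilde S\times\LR$ are complex; call their images in $M$ the \emph{horizontal leaves}. The form $Q$ on $\LR$ gives a closed semipositive $(1,1)$-form $\alpha_V$ on $M$, whose kernel is tangent to these leaves. For the K\"ahler form $\alpha_S+\alpha_V$, the map $f$ is a Riemannian submersion, so pulling back a bundle preserves its mean curvature.

We check the hypothesis of lemma~\ref{lem:trace} for $V_i\subset T_i$ at each point. For the projective model, $\varpi$ is the identity. Otherwise $\rho_i=0$, so $\delta_i=0$. The subbundle $V_i\subseteq V$ has seminegative mean curvature and degree zero, so its mean curvature vanishes. Hence $\mathfrak n=\Hom(H_i,V_i)$ has mean curvature $1$, while $(\End T_i)/\mathfrak n$ is an extension of bundles of mean curvatures $0$ and $-1$. By Bochner's principle there is no nonzero holomorphic map $\mathfrak n\to(\End T_i)/\mathfrak n$. So $\varpi$ preserves $\mathfrak n$. The resulting number $a>0$ is continuous on $M$, and so is constant.

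Apply lemma~\ref{lem:atiyah} to a metric on $\det T_i=\det V_i\otimes\det H_i$ pulled back from $S$. Then $\theta$ has values in $V_i^\perp$. So $R$ preserves $V_i$, and $\tr_{V_i}R=a\tr R$.

Projecting along the horizontal leaves to $V$, and then by $\pi_i$, gives a smooth projection $T_i\to V_i$ which is holomorphic along each horizontal leaf. Use it to project our connection to $V_i$. Along a horizontal leaf, take a holomorphic frame adapted to this projection. The new connection matrix is a diagonal block of the old, so the new $(1,1)$-curvature along the leaf is $R|_{V_i}$.

The integral of a $2$-form against $\alpha_S^{d-1}\wedge\alpha_V^r$ depends only on the $(1,1)$-part of its restriction to the horizontal leaves. On the first Chern class of a bundle pulled back from $S$, this integral is a fixed positive multiple of the degree. Therefore $\deg V_i=a(\deg V_i+\deg H_i)$, that is,
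\[
\delta_i=a(\delta_i+d_i).
\]
So $\delta_i>0$, and lemma~\ref{lem:rho} forces the factor to be projective. Then $a=m_i/(m_i+d_i+1)$, which gives $\delta_i=m_id_i/(d_i+1)$. By lemma~\ref{lem:arakelov}, $d_i=1$.
\end{proof}

\section{The classification}\label{sec:proof}
\begin{proof}[Proof of theorem~\ref{thm:main}]
Assume (1), and keep the notation of section~\ref{sec:KS}. (If $S$ is a point, put $V_i=T_i$ and go to the Euclidean case below.) By lemma~\ref{lem:split} and de Rham's theorem, $\tilde S=\prod S_i$ with $TS_i=H_i$. Call $i$ \emph{Euclidean} if $d_i=0$, \emph{Hermitian} if $m_i=0$, and \emph{Jacobi} otherwise. Only Jacobi indices have $\rho_i\ne0$.

\emph{The product decomposition.} By proposition~\ref{prop:mixed} and lemma~\ref{lem:arakelov}, the $V_i$ for Jacobi $i$ are parallel and mutually orthogonal. Their sum $V'$ has mean curvature $-1/2$. Its orthogonal complement $V''$ is parallel, with mean curvature $0$. There is no nonzero holomorphic map $V''\to V'$. So $V''$ is preserved by every $\pi_j$, and is killed by $\pi_i$ for Jacobi $i$. Thus $V''$ is the sum of the remaining $V_j$, and these are parallel by Bochner's principle.

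It follows that each $V_i$ is preserved by the flat connection $v\mapsto\nabla v+\rho(\cdot)\bar v$. So $\LR=\bigoplus\Lambda_i$, with each summand invariant under $\Gamma=\pi_1(M)$. The period map of $\Lambda_i$ has derivative $\rho_i$, so depends only on the point of $S_i$. By theorem~\ref{thm:fibration},
\[
\tilde M=\prod_iY_i,\qquad Y_i:=S_i\times\Lambda_i,
\]
as complex manifolds. The group $\Gamma$ acts on each factor, affinely on $\Lambda_i$. It remains to identify these actions.

\emph{Euclidean indices.} Here $T_i=V_i$ is unitary flat, and $Y_i$ is a complex affine space. The bundle $T_i$ has a holomorphic reduction to the group $G_0$ of the $i$th factor: this is immediate for a cominuscule factor, and is proposition~\ref{prop:noncomin} otherwise. As $G_0$ is reductive, $\mathrm{GL}(\g_-)/G_0$ embeds equivariantly in a representation of $\mathrm{GL}(\g_-)$. So the reduction is given by a holomorphic section of a unitary flat bundle, and is parallel. The linear part of the action of $\Gamma$ on $Y_i\cong\g_-$ therefore lies in a compact subgroup of $G_0$. We have a Euclidean block.

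\emph{Hermitian indices.} Here the factor is cominuscule and $T_i=H_i$. The tensor $\{\cdot,\cdot\}$ descends to $S$, and is parallel by Bochner's principle. Apply lemma~\ref{lem:atiyah} to the K\"ahler--Einstein metric on $\det H_i$. Then $R$ is pulled back from a parallel form on $S$, and $\theta\colon\bar H_i\to H_i^*$ is an isomorphism.

Let $R'$ be the Levi-Civita curvature of $H_i$. On $M$, the difference $R-R'$ is $\bar\partial$-exact. Wedging with $\alpha_V^r$ and integrating over the fibers, we see that it is $\bar\partial$-exact on $S$. Both forms are harmonic: $R$ because it is parallel, and $R'$ by the Bianchi identity and the Einstein equation. So $R'=R$.

Thus $S_i$ is Hermitian symmetric with negative Ricci curvature. Its complexified isometry algebra $H_i\oplus R(H_i,\bar H_i)\oplus\bar H_i$ is, by the formula for $R$, isomorphic to the graded algebra $\g_{-1}\oplus\g_0\oplus\g_1$ of the $i$th factor. So $Y_i=S_i$ is the domain dual to $X_i$. A finite index subgroup of $\Gamma$ acts on it through $L_i$.

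\emph{Jacobi indices.} Here $X_i=\mathbb P^{m+1}$ with $m=m_i$, and $S_i$ is a hyperbolic plane. The period map from $S_i$ to the Siegel space of $\Lambda_i$ is totally geodesic, because $\rho_i$ is parallel. For a unit vector $e\in H_i$ we have $2\rho_i(e)\rho_i(e)^*=1$ on $V_i$. So in a suitable unitary basis, the symmetric matrix $\rho_i(e)$ is a multiple of the identity. In a suitable symplectic basis, the period map is therefore an isomorphism onto the diagonal $\{zI:z\in\mathbb H\}$.

Hence $\Lambda_i=\R^2\otimes\R^m$, and $Y_i=\mathbb H\times\C^m$ with holomorphic coordinates $z$ and $w=uz+v$, where $u,v\in\R^m$. Each $g\in\Gamma$ acts on $\mathbb H$ through some element of $\mathrm{SL}_2(\R)$. Its linear action on $\Lambda_i$ differs from that of this element by a symplectic map which commutes with all of the complex structures $J_z$. These generate $\End\R^2\otimes1$, so that map is $1\otimes A$ with $A\in\mathrm O(m)$. Including the translation $c(g)$, we find that $g$ acts through $L_i$.

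So $\Gamma\subset\prod L_i$ acts freely, properly discontinuously and cocompactly on the contractible manifold $\prod Y_i$. It is a torsion free cocompact lattice. The Kodaira dimension is $\sum d_i$, as claimed.

Conversely, assume (2). Hermitian and Jacobi blocks are open subsets of $X_i$ with $L_i\subset G_i$, so they carry invariant flat geometries. On a Euclidean block, give the bundle $\g_-\times P$ the Cartan connection $\Ad(p)^{-1}dz+p^{-1}dp$. It is invariant under translations, and under $(z,p)\mapsto(\Ad(g)z,gp)$ for $g\in G_0$. The product geometry descends to $\Gamma\backslash\prod Y_i$. It is minimal because $\prod Y_i$ is Stein, so that the quotient has no rational curves.
\end{proof}

Corollary~\ref{cor:simple} follows: by Bieberbach's theorem, compact quotients of a Euclidean block are finitely covered by tori.

\section{Examples}\label{sec:examples}
\begin{example}
Each block has an invariant K\"ahler form. On the Jacobi block, add $\sum dv_j\wedge du_j$ to the area form of $\mathbb H$. So every quotient in theorem~\ref{thm:main}(2) is K\"ahler. Jacobi blocks do have compact quotients. Take an order $\Lambda$ in an indefinite quaternion division algebra over $\mathbb Q$, and a torsion free finite index subgroup $\Gamma_0$ of its units of norm one. Then $\Gamma_0\ltimes\Lambda$ is a cocompact lattice for $m=2$. These are the threefolds of Jahnke and Radloff \cite{JR1}.
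\end{example}

\begin{example}
The flag varieties of $G_2$, $F_4$ and $E_8$ are not cominuscule. So a minimal geometry with any of these models lives on a finite quotient of a torus. The abelian group schemes of positive Kodaira dimension which \cite{McKay} leaves as possibilities for these models do not occur.
\end{example}

\begin{corollary}
A compact K\"ahler manifold of dimension at least $3$ with a holomorphic conformal structure is a quadric, a finite \'etale quotient of a torus, or a quotient of the Lie ball.
\end{corollary}
\begin{proof}
After perhaps passing to a double covering, the structure is a parabolic geometry modelled on the quadric \cite{CS}. If it is minimal, apply corollary~\ref{cor:simple}. If not, it drops to a point, so the covering is the quadric, which has no nontrivial \'etale quotient.
\end{proof}

\begin{corollary}
Take a compact K\"ahler manifold which is not finitely covered by a torus. Every normal holomorphic parabolic geometry on it with irreducible cominuscule model is flat.
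\end{corollary}
\begin{proof}
If the geometry drops, it is the model geometry. On locally symmetric varieties the result is \cite[theorem 1]{McKayKE}. There remains a quotient of the Jacobi block. Our projective connection differs from the flat one by a trace free section of $S^2T^*M\otimes TM$. Here the maps $\nu(\bar v)$ span $\Hom(TS,V)$, the nilradical of the stabilizer of $V$. The trace free tensors form an irreducible $\mathrm{GL}$-module, whose invariants under this nilradical are $K_S^2\otimes V$. So by \eqref{eq:kills} the difference is $\sum\phi_j(z)\,dz^2\otimes\partial_{w_j}$. The local change of coordinates $w\mapsto w+g(z)$ with $g''=\phi$ removes it.
\end{proof}
For threefolds with projective connections, this flatness was proved by Biswas and Dumitrescu \cite{BD}.

\section{Conclusion}
Up to lifting and finite covering, compact K\"ahler manifolds with holomorphic parabolic geometries are built from three kinds of block, and only projective connections allow the torus fibers to vary. We have classified the manifolds; we have not listed all of the geometries which each one carries. For Cartan geometries which are not parabolic, theorem~\ref{thm:fibration} still gives a smooth family of tori over a canonically polarized base. We do not know whether that base must be locally symmetric, or whether the period map must be totally geodesic.

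\end{document}
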